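\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\mF}{{\mathcal F}}
\newcommand{\mJ}{{\mathcal J}}
\newcommand{\mK}{{\mathcal K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bI}{{\mathbb I}}

\title{Preemptive Job Shops within a Squared Iterated Logarithm of Congestion plus Dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study job shops in which a job may return to a machine any number of times. Suppose there are $n$ jobs and $m$ machines, each job uses at most $\mu$ distinct machines, the largest machine load is $C$, and the longest job has length $D$. We prove that there is a preemptive schedule of length $O((C+D)(1+\log^*\min\{n,\mu\})^2)$. The best published factor for this problem is $O(\log m/\log\log m)$. The same bound holds for packet routing along arbitrary walks. The proof runs small groups of jobs in lockstep, as single customers of a closed queueing network with an explicit stationary distribution. Whether the factor can be made constant remains open.
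\end{abstract}

\section{Introduction}
This paper asks how closely the length of an optimal preemptive job shop schedule is determined by its two obvious lower bounds. Earlier upper bounds were obtained by delaying jobs at random and then repairing their collisions. Here collisions are resolved by a stationary queueing network. An informal account of the argument is given in Section \ref{heuristic}.

A \textit{job shop} has $m$ machines and $n$ jobs. A job is a finite sequence of operations, to be performed in order, and each operation requires a given machine for a given positive time. A machine works on one operation at a time. In a \textit{preemptive} schedule an operation may be interrupted and resumed later. Let $p_{ij}$ be the total time that job $j$ requires on machine $i$. No schedule is shorter than the \textit{congestion} or the \textit{dilation},
\begin{equation*}
C=\max_i\sum_j p_{ij},\qquad D=\max_j\sum_i p_{ij}.
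\end{equation*}
A shop is \textit{acyclic} if no job has two operations on the same machine.

In 1994, Leighton, Maggs and Rao \cite{LMR} proved that acyclic shops with unit operations have schedules of length $O(C+D)$. This is packet routing along paths that repeat no edge. For general shops, Shmoys, Stein and Wein \cite{SSW} and Goldberg, Paterson, Srinivasan and Sweedyk \cite{GPSS} found schedules within polylogarithmic factors of $C+D$. In 2002, Feige and Scheideler \cite{FS} showed that without preemption a nearly logarithmic factor is unavoidable, and Mastrolilli and Svensson \cite{MS} later proved a corresponding hardness result. With preemption, Feige and Scheideler obtained a doubly logarithmic factor for acyclic shops. In 2006, Bansal, Kimbrel and Sviridenko \cite{BKS} obtained the factor $O(\log m/\log\log m)$ for all preemptive shops. We know of no published improvement on this, and of no family of preemptive shops that needs an unbounded factor.

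Let $\mu\leq m$ be the largest number of distinct machines used by a job. We show that every job shop has a preemptive schedule of length
\begin{equation}\label{main}
O\Big((C+D)\big(1+\log^*\min\{n,\mu\}\big)^2\Big).
\end{equation}
So the worst ratio to $C+D$ grows more slowly than every fixed iterate of the logarithm, and more slowly than $a^{\log^* m}$ for every $a>1$. We fall short of a constant factor. The result concerns the existence of schedules, and we make no claim about running time.

The proof rests on three observations. First, a group of jobs that follows a fixed timetable, and always pauses as a whole, behaves like one customer who holds several machines at once. Such customers can be served in a closed network with a known stationary distribution. The service rates have the balance property that underlies the product form and insensitivity of processor sharing networks, see Kelly \cite{Kelly} and Bonald and Prouti\`ere \cite{BP}. Our balance function counts the rooted spanning forests of a conflict graph.

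Second, the jobs that this network fails to finish form clusters that are rarely large. Solving small leftover components separately is an idea of Beck \cite{Beck}, and Rabani and Tardos \cite{RT} treated delayed packets in an iterated logarithmic number of stages. We schedule each small cluster recursively and return it to a new network as a single customer. Each repetition makes the failure probability exponentially smaller.

Third, a cluster can be made to contain all the remaining jobs that use a given machine heavily. Different recursive calls then deal with different ranges of the values $p_{ij}$ on that machine. As a result their costs add rather than multiply.

The main results are placed as follows. Proposition \ref{failure} bounds the probability of failure in the network. Theorem \ref{few jobs} gives the bound in terms of $n$, and Theorem \ref{few neighbours} removes the dependence on $n$ by the Lipschitz percolation argument of Dirr, Dondl, Grimmett, Holroyd and Scheutzow \cite{DDGHS}. Theorem \ref{final} is the bound \eqref{main}. Corollary \ref{nonpreemptive} treats non-preemptive shops and packet routing.

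\subsection{Organization}
Section \ref{heuristic} describes the construction informally. Section \ref{network} defines the closed network and studies its stationary behaviour and its large deviations. Section \ref{clusters} studies random families of clusters. Section \ref{system} combines the two and proves the bounds on schedule length.

\subsection{Notation}
The set of jobs is $\mJ$. We write $\log^* x$ for the number of times $\log_2$ must be applied to $x$ to reach a value at most $1$. A shop is \textit{normalized} if $C\leq 1$ and $D\leq 1$. Any subset of the jobs of a normalized shop is again a normalized shop.

Suppose $p_{ij}>0$. Job $j$ is \textit{$N$-heavy} on machine $i$ if $p_{ij}>1/N$, and is \textit{$N$-light} on $i$ otherwise. For an integer $k\geq0$ we define the \textit{bundle}
\begin{equation*}
Q_{ik}=\{j: 2^{-k-1}<p_{ij}\leq 2^{-k}\}.
\end{equation*}
In a normalized shop each job lies in at most $2^{k+1}$ bundles with second index $k$.

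A \textit{timetable} of length $\tau$ divides $[0,\tau)$ into finitely many intervals and says which jobs run in each. A running job advances through its operations at unit speed, and every job finishes by time $\tau$. We take the intervals short enough that no job changes operation inside one. The \textit{multiplicity} on a machine is the largest number of jobs that run on it simultaneously. Thus a preemptive schedule is a timetable of multiplicity at most $1$.

A timetable of length $\tau$ and multiplicity at most $K$ gives a preemptive schedule of length $K\tau$: stretch each interval by the factor $K$ and let each machine serve its jobs in turn.

\section{A heuristic account of the construction}\label{heuristic}
Nothing in this section is used in the proofs.

Release the jobs of a normalized shop at random times, and let each machine share its effort among the jobs present. If this system is lightly loaded and stationary, a job meets few other jobs on average, however often it revisits a machine. So in constant time all but a small fraction of the jobs finish. We call this tier $0$.

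Suppose that after some tiers the unfinished jobs have density $N^{-3}$. Join two jobs if they are $N$-heavy on a common machine. This graph has degree below $N^2$, so the unfinished jobs split into small components. Let $s$ be a small power of $N$. By induction, each component with at most $s$ jobs has a good timetable of its own. Pausing the whole component does not damage that timetable. Moreover, no two components are heavy on the same machine, so only their light work has to be coordinated.

This light work is very sparse. We can therefore put many copies of every component into one network and keep any copy that finishes almost without delay. A component survives the tier only if all its copies are delayed or if it has more than $s$ jobs. Both events have probability exponentially small in a power of $N$. After $r=O(\log^* n)$ tiers no job is left.

We run all the tiers at the same time, and count the jobs that can be on one machine. The light work of each tier contributes one job. A component that is heavy on the machine brings in its own tiers, at most $r$ of them, and its own subcomponents. But each such component uses up one of the $r$ ranges of $p_{ij}$ between successive heaviness thresholds. The multiplicity is therefore at most $r^2$.

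\section{A closed network of blocks}\label{network}
A \textit{block} of length $\tau$ is a right-continuous step function $b$ from $[0,\tau)$ to sets of machines. At position $y$ the block \textit{holds} the machines in $b(y)$. Its \textit{width} is $\max_y|b(y)|$, and its \textit{load} on machine $i$ is the measure of $\{y:i\in b(y)\}$. A set of blocks \textit{fits into time $\ell$} if all of them can be run from $0$ to $\tau$ within time $\ell$, at unit speed and with finitely many interruptions, so that blocks running simultaneously hold disjoint sets of machines.

In this section we fix finitely many blocks of length $\tau$ and width at most $s$, whose total load on each machine is at most $\Lambda$. We also fix $\eta>0$ and a positive integer $M$, and we put
\begin{equation*}
\ell=\tau+2\eta,\qquad \beta=\frac{\eta}{\ell},\qquad \theta=\frac{Ms\Lambda}{\ell}.
\end{equation*}

The network contains $M$ \textit{copies} of each block. A copy $c$ of block $b$ has a position $x_c$ on a circle $[0,\ell)$. It holds $b(x_c)$ if $x_c<\tau$, and holds nothing otherwise. In state $x$, the \textit{conflict graph} $G=G(x)$ joins two copies if they hold a common machine. Let $d_c$ be the degree of $c$ in $G$.

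For a graph $G$, let $W(G)$ be the number of spanning forests of $G$ with one root chosen in each tree. The function $W$ is multiplicative over connected components, and it equals $1$ on graphs without edges. A rooted forest of $G-c$ can be extended by making $c$ a new root, or by attaching $c$ as a leaf to any neighbour. Hence
\begin{equation}\label{insert}
W(G)\geq(1+d_c)\,W(G-c).
\end{equation}
We let each copy move round its circle at speed
\begin{equation}\label{speed}
v_c(x)=\frac{W(G(x)-c)}{W(G(x))}.
\end{equation}
An isolated copy has speed $1$, and in general $0<v_c\leq 1/(1+d_c)$.

These speeds can be realized by preemption. Take a time interval in which no copy changes the set it holds. Divide it equally among all orderings of the copies. In the part given to an ordering, allow a copy to run if it precedes all its neighbours. Copies that run together then hold disjoint sets. Copy $c$ is offered the fraction $1/(1+d_c)$ of the interval, and it uses the fraction $v_c$.

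\subsection{Balance and stationary behaviour}
Let $\bP_0$ be the law under which the positions are independent and uniform. Let $\bP$ be the law with density $W(G(x))/\bE_0W(G)$ with respect to $\bP_0$.

\begin{proposition}\label{stationary}
The motion with speeds \eqref{speed} preserves $\bP$.
\end{proposition}
\begin{proof}
The breakpoints of the blocks cut the state space into finitely many boxes. On each box the velocity is constant and has positive coordinates. So trajectories are defined forwards and backwards, and they cross finitely many faces in bounded time. The trajectories that meet a face of codimension two or more fill a null set.

Outside a null set, the time $t$ map is a locally affine bijection. Suppose a trajectory crosses a face normal to the unit vector $e_c$, and its velocity changes from $v^-$ to $v^+$. The derivative of the map is then multiplied by $I+(v^+-v^-)e_c^{\mathsf T}/v_c^-$, which has determinant $v_c^+/v_c^-$. The graph $G-c$ is the same on both sides of the face, so by \eqref{speed} this determinant is $W(G^-)/W(G^+)$. The Jacobian of the time $t$ map is therefore $W(G(x(0)))/W(G(x(t)))$, and the result follows by a change of variables.
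\end{proof}

\subsection{Large deviations}
We first show that under $\bP$ most copies in any given set are isolated and behave like independent uniform points.

\begin{proposition}\label{moment}
Suppose $\theta\leq 1/100$. Let $g:[0,\ell)\to[\frac12,1]$ be a step function with mean $\bar g$. Put $\phi_c=g(x_c)$ if $c$ is isolated, and $\phi_c=2$ otherwise. Then for every set $U$ of copies,
\begin{equation*}
\bE\prod_{c\in U}\phi_c\leq\big(\bar g\,e^{100\theta}\big)^{|U|}.
\end{equation*}
\end{proposition}
\begin{proof}
For a set $K$ of copies let $G[K]$ be the induced graph, and define
\begin{equation*}
w(K)=\bE_0\big[W(G[K])\,\bI[G[K]\text{ is connected}]\big].
\end{equation*}
In a connected graph on $k$ vertices, every rooted forest lies in a spanning tree. Given the tree, the forest is determined by saying of each edge whether it is absent and, if not, which way it points towards its root. So $W$ is at most $3^{k-1}$ times the number of spanning trees.

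Given the position of one copy, the $\bP_0$-probabilities that the other copies conflict with it sum to at most $\theta$. Summing out leaves one at a time, and using Cayley's formula, we obtain for each copy $c$
\begin{equation*}
\sum_{K\ni c,\,|K|=k}w(K)\leq(3\theta)^{k-1}\frac{k^{k-2}}{(k-1)!}\leq\frac{(3e\theta)^{k-1}}{k}.
\end{equation*}
Hence
\begin{equation}\label{trees}
\sum_{K\ni c,\,|K|\geq2}4^{|K|}w(K)\leq\frac{24e\theta}{1-12e\theta}\leq100\theta.
\end{equation}

Split the expectation according to the collection $\mK$ of vertex sets of those components of $G$ that meet $U$ and have at least two vertices. Let $R$ be the set of copies outside $U\cup\bigcup\mK$. On the event that this collection is $\mK$, the quantity $W(G)\prod_{c\in U}\phi_c$ is at most
\begin{equation*}
W(G[R])\prod_{K\in\mK}2^{|K|}W(G[K])\,\bI[G[K]\text{ is connected}]\prod_{c\in U\setminus\bigcup\mK}g(x_c).
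\end{equation*}
These factors are independent under $\bP_0$. Also $W(G[R])\leq W(G)$ by \eqref{insert}, and $\bar g\geq\frac12$. Therefore
\begin{equation*}
\bE\prod_{c\in U}\phi_c\leq\bar g^{|U|}\sum_{\mK}\prod_{K\in\mK}4^{|K|}w(K)
\leq\bar g^{|U|}\exp\Big\{\sum_{K\cap U\neq\emptyset,\,|K|\geq2}4^{|K|}w(K)\Big\},
\end{equation*}
and \eqref{trees} completes the proof.
\end{proof}

\begin{proposition}\label{failure}
Suppose $\theta\leq\beta^2/800$. There is a random set $F$ of blocks such that the blocks outside $F$ always fit into time $\ell$ and, for every set $S$ of blocks,
\begin{equation*}
\bP(S\subseteq F)\leq\exp\{-M\beta^2|S|/8\}.
\end{equation*}
\end{proposition}
\begin{proof}
Start the network with law $\bP$ and run it for time $\ell$. Call a copy \textit{successful} if it starts in the arc $[\ell-\eta,\ell)$ and is non-isolated for a total time of at most $\eta$. Such a copy travels at least $\ell-\eta=\tau+\eta$, so it traverses $[0,\tau)$. Let $F$ be the set of blocks with no successful copy. Keeping one successful copy of every other block shows that these blocks fit into time $\ell$.

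Let $U$ be the set of copies of blocks in $S$. Let $X$ be the number of them that start in the arc, and let $Y$ be the time average of the number of them that are non-isolated. If $S\subseteq F$ then $Y\geq\beta X$.

Put $\kappa=100\theta\leq\beta^2/8$. Jensen's inequality, Proposition \ref{stationary}, and Proposition \ref{moment} with $g=1$ give $\bE2^Y\leq e^{\kappa|U|}$. Next take $g=\frac12$ on the arc and $g=1$ elsewhere. Copies in the arc are isolated, so $2^{-X}\leq\prod_{c\in U}\phi_c$ at time $0$. Thus $\bE2^{-X}\leq e^{(\kappa-\beta/2)|U|}$. By the inequalities of Cauchy--Schwarz and Jensen,
\begin{equation*}
\bP(Y\geq\beta X)\leq\bE2^{(Y-\beta X)/2}\leq\big(\bE2^Y\big)^{1/2}\big(\bE2^{-X}\big)^{\beta/2}\leq e^{(\kappa-\beta^2/4)|U|}.
\end{equation*}
Since $|U|=M|S|$, the result follows.
\end{proof}

\section{Random families of clusters}\label{clusters}
We now describe the jobs that remain unfinished. Throughout this section the shop is normalized. A \textit{family} is a collection of disjoint non-empty sets of jobs, which we call \textit{clusters}. A random family $\mF$ is \textit{$(\epsilon,\lambda)$-sparse} if there are deterministic weights $z(A)\geq0$, for non-empty $A\subseteq\mJ$, such that
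\begin{align}
\bP(A_1,\dots,A_k\in\mF)&\leq z(A_1)\cdots z(A_k)&&\text{for all disjoint }A_1,\dots,A_k,\label{joint}\\
\sum_{A\ni j}z(A)e^{\lambda|A|}&\leq\epsilon&&\text{for all }j\in\mJ.\label{norm}
\end{align}
Condition \eqref{norm} is of the kind used in cluster expansions, and the induction in the next proof is standard there, see Koteck\'y and Preiss \cite{KP}.

\subsection{Merging neighbours}
\begin{proposition}\label{merge}
Let $\mF$ be $(\epsilon,\lambda)$-sparse. Fix a graph on $\mJ$ whose closed neighbourhoods have at most $\Delta$ vertices, where $\epsilon\Delta\leq\lambda/2$. Merge clusters that are joined by an edge until no such pair remains. The resulting family is $(\epsilon,\lambda/2)$-sparse.
\end{proposition}
\begin{proof}
Say that two disjoint sets \textit{touch} if an edge joins them. Let $z'(B)$ be the sum of $\prod_Az(A)$ over the partitions of $B$ that are connected under touching. Disjoint new clusters are built from disjoint old ones, so $z'$ satisfies \eqref{joint}.

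Put $y(A)=z(A)e^{\lambda|A|/2}$. Consider the connected collections of disjoint sets that contain $A$ and whose members are all within $d$ touching steps of $A$. Let $\Sigma_d(A)$ be the sum of $\prod_{A'\neq A}y(A')$ over these collections. We claim that $\Sigma_d(A)\leq e^{\lambda|A|/2}$. This holds for $d=0$. Splitting a breadth-first spanning tree at its root gives, by induction,
\begin{equation*}
\Sigma_d(A)\leq\prod_{A'\text{ touching }A}\big(1+y(A')\Sigma_{d-1}(A')\big)\leq e^{\epsilon\Delta|A|}\leq e^{\lambda|A|/2}.
\end{equation*}
Consequently $\sum_{B\ni j}z'(B)e^{\lambda|B|/2}\leq\sum_{A\ni j}y(A)e^{\lambda|A|/2}\leq\epsilon$.
\end{proof}

\subsection{Large loads}
A sparse family may still place a large load on some machine. When this load comes from light jobs, many jobs must be involved, and we can collect them into one large cluster.

\begin{proposition}\label{overload}
Let $N$ be a power of two that exceeds a suitable absolute constant. Let $\mF$ be $(\epsilon,\lambda)$-sparse, with $\epsilon\leq1/N$ and $\lambda\geq N^{-1/4}$. Then its clusters can be merged into a $(2\epsilon,\lambda/2)$-sparse family with the following property. On each machine, the $N$-light jobs that lie in clusters of size less than $\sqrt N$ have total work at most $6/\sqrt N$.
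\end{proposition}
\begin{proof}
Consider the bundles $Q=Q_{ik}$ with $2^k\geq N$, and put $h_Q=|Q|/\sqrt N+2^{k/2}$. At first all clusters are unmarked. While some $Q$ has at least $h_Q$ jobs in unmarked clusters, merge all the unmarked clusters that meet $Q$ and mark the result. A marked cluster has at least $\sqrt N$ jobs. When the procedure stops, the $N$-light work of the unmarked clusters on machine $i$ is at most
\begin{equation*}
\sum_{k:\,2^k\geq N}2^{-k}\Big(\frac{|Q_{ik}|}{\sqrt N}+2^{k/2}\Big)\leq\frac{2}{\sqrt N}+\frac{4}{\sqrt N}.
\end{equation*}

Let $z^*(B)$ be the sum of $\prod_Az(A)$ over all $Q$ with $h_Q\leq|B|$ and all partitions of $B$ into sets that meet $Q$. The weights $z+z^*$ satisfy \eqref{joint} for the new family. In each term of $z^*(B)$ we have $e^{\lambda|B|/2}\leq e^{3\lambda|B|/4-\lambda h_Q/4}$. Single out the part $A$ that contains a given job $j$. By \eqref{norm}, the sum over the other parts contributes a factor of at most $e^{\epsilon|Q|}$. So
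\begin{equation}\label{marked}
\sum_{B\ni j}z^*(B)e^{\lambda|B|/2}\leq\sum_{A\ni j}z(A)e^{3\lambda|A|/4}\sum_{Q:\,Q\cap A\neq\emptyset}e^{\epsilon|Q|-\lambda h_Q/4}.
\end{equation}
For large $N$ we have $\epsilon\leq\lambda/(4\sqrt N)$. Also $\lambda2^{k/2}\geq2^{k/4}$. The inner sum is therefore at most
\begin{equation*}
|A|\sum_{k:\,2^k\geq N}2^{k+1}\exp\{-2^{k/4}/4\}\leq\frac{|A|}{4N^{1/4}}\leq e^{\lambda|A|/4},
\end{equation*}
again for large $N$. Thus \eqref{marked} is at most $\epsilon$, and $z+z^*$ satisfies \eqref{norm} with parameters $(2\epsilon,\lambda/2)$.
\end{proof}

\subsection{Removing small clusters}
\begin{proposition}\label{thin}
Let $\mF$ be $(\epsilon,\lambda)$-sparse and let $\mF'$ be a random subfamily. Suppose that, given $\mF$, any $k$ of its clusters of size at most $s$ all belong to $\mF'$ with probability at most $e^{-k\lambda s/2}$. Then $\mF'$ is $(\epsilon e^{-\lambda s/2},\lambda/2)$-sparse.
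\end{proposition}
\begin{proof}
Take $z'(A)=e^{-\lambda s/2}z(A)$ if $|A|\leq s$, and $z'(A)=z(A)$ otherwise. Then \eqref{joint} holds for $\mF'$, and in both cases $z'(A)e^{\lambda|A|/2}\leq e^{-\lambda s/2}z(A)e^{\lambda|A|}$.
\end{proof}

\section{A scheduling system}\label{system}
We now alternate the network of Section \ref{network} with the operations of Section \ref{clusters}. Let $s_1$ be a sufficiently large power of two. It is an absolute constant. Put $N_0=1$ and $\ell_0=s_1/2$, and for $t\geq1$ define
\begin{gather*}
s_{t+1}=2^{\lfloor\sqrt{s_t}\rfloor},\qquad N_t=s_t^{24},\qquad\epsilon_t=N_t^{-3},\qquad\lambda_t=8^{-t},\\
\tau_t=\ell_{t-1}+\frac2{s_t},\qquad\ell_t=\tau_t+\frac2{s_t}.
\end{gather*}
Since $s_1$ is large, for all $t\geq1$ we have
\begin{equation}\label{parameters}
s_{t+1}\geq s_t^2,\qquad\lambda_t\geq s_t^{-1/4},\qquad e^{-\lambda_ts_t/8}\leq\epsilon_{t+1},\qquad 1\leq\ell_t\leq s_1.
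\end{equation}
In particular $s_{t+2}\geq2^{s_t}$, so
\begin{equation}\label{growth}
s_r\geq x\quad\text{for }r=1+2\log^*x.
\end{equation}

We will prove the following statement by induction on $r\geq1$.

\medskip\noindent\textbf{Statement $S(r)$.} \textit{Every normalized shop with at most $s_r$ jobs has a timetable of length $\tau_r$ with these properties on each machine $i$.}

\textit{a) At most one job that is $N_r$-light on $i$ runs on $i$ at any time.}

\textit{b) If $0\leq a<r$ and no job is $N_a$-heavy on $i$, then the multiplicity on $i$ is at most $(r-a)r$.}

\medskip\noindent No job of a normalized shop is $N_0$-heavy. So b) always applies with $a=0$, and it bounds the multiplicity by $r^2$.

\subsection{Tiers}
The next proposition places no restriction on the number of jobs.

\begin{proposition}\label{tiers}
Let $r\geq1$ and assume $S(t)$ for $1\leq t<r$. Every normalized shop has a random partition $\mJ=\mJ_0\cup\dots\cup\mJ_{r-1}\cup Z$, and random timetables $T_t$ of length $\ell_t$ for the sets $\mJ_t$, such that $Z$ is the union of an $(\epsilon_r,\lambda_r)$-sparse family and the following always hold on each machine $i$.

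a) In $T_t$, at most one job that is $N_t$-light on $i$ runs on $i$ at any time.

b) If $0\leq a<r$ and no job is $N_a$-heavy on $i$, then the multiplicities of $T_0,\dots,T_{r-1}$ on $i$ sum to at most $(r-a)r$.
\end{proposition}
\begin{proof}
For tier $0$, regard each job as a block of length $1$ and width $1$, which holds nothing after its last operation. Apply Proposition \ref{failure} with $\Lambda=1$, $\ell=\ell_0$ and $M=\lfloor\ell_0/7200\rfloor$. Here $\beta\geq1/3$, so its hypothesis holds. Let $\mJ_0$ be the set of jobs outside $F$, and let $T_0$ be their schedule. The singletons of $F$ satisfy \eqref{joint} with weight $e^{-M/72}$. As $s_1$ is large, they form an $(\epsilon_1,\lambda_1)$-sparse family.

Now let $1\leq t<r$, and suppose that the remaining jobs form an $(\epsilon_t,\lambda_t)$-sparse family. Write $s=s_t$ and $N=N_t$. Join two jobs if they are both $N$-heavy on some machine. A job is $N$-heavy on fewer than $N$ machines, and a machine has fewer than $N$ such jobs. So Proposition \ref{merge} applies with $\Delta=N^2$. By \eqref{parameters}, Proposition \ref{overload} applies to its output. We obtain a $(2\epsilon_t,\lambda_t/4)$-sparse family in which, for each machine $i$,
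\begin{equation}\label{closed}
\text{all remaining jobs that are $N_t$-heavy on $i$ lie in one cluster.}
\end{equation}

Condition on this family. Give each cluster of size at most $s$ a timetable from $S(t)$. Associate with it the block of length $\tau_t$ that holds machine $i$ whenever a job that is $N$-light on $i$ runs on $i$. These blocks have width at most $s$. By Proposition \ref{overload}, their total load on each machine is at most $\Lambda=6s^{-12}$. Take $\eta=1/s$ and $M=s^6$. Then $\ell=\ell_t$, $\beta\geq s^{-2}$ and
\begin{equation*}
\theta\leq6s^{-5}\leq\beta^2/800.
\end{equation*}
By Proposition \ref{failure}, any $k$ of the blocks all lie in $F$ with probability at most $e^{-ks^2/8}$.

Let $\mJ_t$ be the union of the clusters whose blocks lie outside $F$. Define $T_t$ by letting each such cluster follow its own timetable while its block runs, and pausing all its jobs otherwise. Property a) holds within a cluster by $S(t)$, and between clusters because running blocks hold disjoint sets. By Proposition \ref{thin} and \eqref{parameters}, the clusters not in $\mJ_t$ form an $(\epsilon_{t+1},\lambda_{t+1})$-sparse family. This completes the construction.

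It remains to prove b). By a), the jobs that are light on $i$ in their own tier contribute at most $r$ in total. Let $t_1<\dots<t_k$ be the tiers $t$ for which $\mJ_t$ contains a job that is $N_t$-heavy on $i$. Put $t_0=a$, so that $t_0<t_1$. By \eqref{closed}, the jobs of $\mJ_{t_h}$ that are $N_{t_h}$-heavy on $i$ lie in a single cluster $A_h$, and no such job remains after tier $t_h$. Hence no job of $A_h$ is $N_{t_{h-1}}$-heavy on $i$; for $h=1$ this is our hypothesis. By part b) of $S(t_h)$, the cluster $A_h$ has multiplicity at most $(t_h-t_{h-1})t_h$ on $i$. The total is therefore at most
\begin{equation*}
r+\sum_{h=1}^k(t_h-t_{h-1})t_h\leq r+(r-1-a)r=(r-a)r.\qedhere
\end{equation*}
\end{proof}

\subsection{Shops with few jobs}
\begin{theorem}\label{few jobs}
The statement $S(r)$ holds for every $r\geq1$.
\end{theorem}
\begin{proof}
Assume $S(t)$ for $1\leq t<r$, and write $s=s_r$ and $N=N_r$. Apply Proposition \ref{tiers} to a normalized shop with at most $s$ jobs. Since $\bP(Z\neq\emptyset)\leq s\epsilon_r<1$, we may fix an outcome with $Z=\emptyset$.

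Delay $T_0,\dots,T_{r-1}$ by independent uniform times in $[0,1/s]$, and run them simultaneously. This gives a timetable of length $\ell_{r-1}+1/s$ that satisfies part b) of $S(r)$.

Call a time \textit{bad} if on some machine two jobs that are $N$-light on it are both running there. An $N$-light job is $N_t$-light for every $t<r$, so the two jobs must come from different tiers. At any fixed time, job $j'$ runs on machine $i$ with probability at most $sp_{ij'}$. So if $j$ and $j'$ are in different tiers and are both $N$-light on $i$, their expected time together on $i$ is at most $sp_{ij}p_{ij'}\leq sp_{ij}/N$. Summing over machines and pairs of jobs, the bad times have expected measure at most $s^3/N$.

Fix delays for which the measure is at most $s^3/N$. Stretch each bad interval by the factor $s$, and run its jobs one at a time. This establishes a) and preserves b). It adds at most $s^4/N\leq1/s$ to the length, which is then at most $\tau_r$.
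\end{proof}

\subsection{Shops with few neighbours}
Call two jobs \textit{neighbours} if they use a common machine, and count each job as its own neighbour. When there are many jobs, every run of Proposition \ref{tiers} may leave some of them unfinished. We patch together independent runs so that each machine sees only two. The path counting below adapts that of \cite{DDGHS} from independent sites to sparse families.

\begin{theorem}\label{few neighbours}
If every job of a normalized shop has at most $s_r$ neighbours, then the shop has a timetable of length $s_1$ and multiplicity at most $2r^2$.
\end{theorem}
\begin{proof}
By Theorem \ref{few jobs}, Proposition \ref{tiers} applies. Take independent runs of it, indexed by $k=0,1,2,\dots$, and let $\mF_k$ be the sparse family left by run $k$. Running the tiers of run $k$ simultaneously gives a timetable for the jobs outside $\bigcup\mF_k$. It has length at most $s_1$ and multiplicity at most $r^2$.

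Consider walks on pairs $(j,k)$, where $k$ is called the height. A walk starts anywhere at height $0$ and makes steps of two kinds. If $j\in A\in\mF_k$, it may step up from $(j,k)$ to $(j',k+1)$ for any $j'\in A$. If $k\geq1$, it may step down from $(j,k)$ to $(j',k-1)$ for any neighbour $j'$ of $j$.

A shortest walk to height $K$ uses no pair $(A,k)$ twice, since it could skip from the first use to the end of the second. By \eqref{joint} and independence, a prescribed walk with this property is available with probability at most the product of $z(A)$ over its up steps. If it has $u$ up steps then it has $u-K$ down steps, and these can be interleaved in at most $4^u$ ways. A down step has at most $s_r$ choices. The choices for an up step from job $j$ have total weight $\sum_{A\ni j}|A|z(A)\leq\epsilon_r/\lambda_r$. So height $K$ is reached with probability at most
\begin{equation*}
n\sum_{u\geq K}\Big(\frac{4s_r\epsilon_r}{\lambda_r}\Big)^u,
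\end{equation*}
which tends to $0$ as $K\to\infty$.

Fix an outcome in which the reachable heights are bounded. Let $h(j)$ be the largest $k$ for which $(j,k)$ can be reached. Then $j\notin\bigcup\mF_{h(j)}$, as otherwise the walk could step up to $(j,h(j)+1)$. The down steps show that $|h(j)-h(j')|\leq1$ for neighbours $j$ and $j'$. Let each job $j$ run exactly when it does in run $h(j)$. The jobs that use one machine are pairwise neighbours, so they come from at most two runs.
\end{proof}

\subsection{The length of an optimal schedule}
\begin{theorem}\label{final}
Every job shop has a preemptive schedule of length
\begin{equation*}
O\Big((C+D)\big(1+\log^*\min\{n,\mu\}\big)^2\Big),
\end{equation*}
where the implied constant is absolute.
\end{theorem}
\begin{proof}
Rescale time so that $\max\{C,D\}=1$. Theorem \ref{few jobs} and \eqref{growth} give a timetable of length at most $s_1$ and multiplicity at most $(1+2\log^*n)^2$. This proves the bound in terms of $n$.

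For the bound in terms of $\mu$, let $\nu$ be the least power of two with $\nu\geq\mu$. We split the jobs that use machine $i$ into groups, and give each group a speed. The $\nu$-heavy jobs, of which there are fewer than $\nu$, form one group of speed $1$. Each bundle $Q_{ik}$ with $2^k\geq\nu$ is cut into groups of $\nu$ jobs and at most one smaller group, all of speed $\nu2^{-k}$. The speed of a full group is at most twice its work on $i$. The speeds of the smaller groups sum to at most $2$. So all the speeds on machine $i$ sum to at most $5$.

Form a new shop with one machine for each group, dividing the length of each operation by the speed of its group. A job that was $\nu$-light on $i$ needs time at most $1/\nu$ on the corresponding new machine. The new shop therefore has congestion at most $1$ and dilation at most $1+\mu/\nu\leq2$. Each of its jobs has at most $\mu\nu\leq2\mu^2$ neighbours. After halving all lengths we may apply Theorem \ref{few neighbours} with $r=1+2\log^*(2\mu^2)$. So the new shop has a preemptive schedule of length $O((1+\log^*\mu)^2)$.

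Consider an interval of this schedule, of length $y$. The progress made in it corresponds to at most $5y$ units of work on each original machine, and each job uses only one machine. Stretching every interval by the factor $5$ thus gives a schedule for the original shop.
\end{proof}

Preemption can be removed by aligning operations with dyadic intervals, in the manner of \cite{SSW,GPSS}.

\begin{corollary}\label{nonpreemptive}
If all operation lengths lie in $[1,P]$, there is a non-preemptive schedule whose length is at most $O(1+\log P)$ times the bound \eqref{main}. In particular, packets on arbitrary prescribed walks can be routed in $O((C+D)(1+\log^*D)^2)$ steps, where $C$ counts every traversal of an edge.
\end{corollary}
\begin{proof}
Round each length up to a power of two. Apply Theorem \ref{final} with every rounded length doubled, and let $T$ be the length of the resulting schedule. The \textit{window} of an operation runs from its start to its completion. The window of an operation of rounded length $w$ has length at least $2w$, so it contains a \textit{slot} $[aw,(a+1)w)$ with $a$ an integer.

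Fix a machine and a value of $w$. The operations whose available slots all lie among $q\geq1$ consecutive slots have windows that together span less than $(q+2)w$. So there are fewer than $(q+2)/2$ such operations, and hence at most $q$. By Hall's theorem, the operations with this machine and this length can be given distinct slots within their windows.

List the distinct slots that are used, of all lengths, in order of left endpoint. Execute them one after another, running in parallel the operations given to the same slot. These operations use different machines. The windows of a job are disjoint and ordered, so its operations are executed in order. Each value of $w$ contributes time at most $T$, and there are $O(1+\log P)$ values. For packet routing the machines are the edges, $P=1$ and $\mu\leq D$.
\end{proof}

\section{Conclusion}
Congestion and dilation determine the length of an optimal preemptive schedule to within the square of an iterated logarithm, however often jobs revisit machines. The argument never examines the order of the operations within a job, because the stationary distribution of the network is known for every order.

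We have not decided whether $O(C+D)$ is always achievable. One factor of $\log^*$ in our bound counts the tiers, and the other counts the clusters that can be heavy on one machine. Reaching a constant by this method would require, at the least, a way for different tiers to share a machine without disturbing each other.

\end{document}
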